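\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pin}{p_{\mathrm{in}}}
\newcommand{\pout}{p_{\mathrm{out}}}
\newcommand{\pbd}{p_{\mathrm{bd}}}
\newcommand{\rk}{\mathrm{rank}}

\title{Optimal Clan and Ramsey Embeddings into Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A clan embedding represents each vertex of a graph by several copies in a tree. One copy is the chief, and the chief of $x$ must be close to some copy of every other vertex $y$. Filtser and Le determined the optimal trade-off between distortion and the number of copies, but lost a $\log\log n$ factor when the tree has to be built from edges of the graph. We remove this factor for the entire range of parameters. For every $k\ge1$, every weighted $n$-vertex graph has a random spanning clan embedding with distortion $O(k)$ in which each vertex has at most $n^{1/k}$ copies in expectation. In particular, $1+\eps$ copies suffice for distortion $O(\frac{\log n}{\eps})$. Both bounds match the known lower bounds.

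We also construct optimal Ramsey spanning trees: for every $k\ge 1$ there is a random spanning tree in which each vertex, with probability at least $n^{-1/k}$, has stretch $O(k)$ to all other vertices. The previous bound was $O(k\log\log n)$. As applications, we obtain Ramsey spanning tree covers with constant stretch and sublinear size and, for polynomially bounded weights, routing with stretch $O(\log n)$ and tables of constant expected size.
\end{abstract}

\section{Introduction}
Many problems on a weighted graph become easy when the graph is replaced by a tree. A single tree cannot preserve all distances: the $n$-cycle already requires distortion $\Omega(n)$ \cite{RR98}. Three relaxations avoid this obstacle. A \emph{stochastic} embedding preserves each distance in expectation \cite{Bar96,FRT04}. A \emph{Ramsey-type} embedding preserves all distances from a large set of vertices \cite{BLMN05,MN07}. A \emph{clan} embedding preserves all distances, but may duplicate vertices \cite{FL21}. When the host tree is arbitrary, the optimal bounds for all three are known up to constant factors.

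In routing and other network applications, the tree must use edges of the graph. Spanning versions of the three embeddings were constructed in \cite{AN19,ACEFN20,FL21}. All rely on the petal decomposition of Abraham and Neiman, and all lose a factor of $\log\log n$. Hajiaghayi \cite{Haj26} recently removed this factor for stochastic embeddings, proving the conjecture of Alon, Karp, Peleg and West \cite{AKPW95}. We remove it for the other two, where the distortion guarantee is worst-case.

\paragraph{Spanning clan embeddings.}
A clan embedding $(f,\chi)$ of $G$ into a tree $\cT$ gives each vertex $x$ a set of copies $f(x)\subseteq V(\cT)$ and a chief $\chi(x)\in f(x)$. It is \emph{spanning} if every edge of $\cT$ is a copy of an edge of $G$. It has distortion $D$ if $\min_{y'\in f(y)}d_\cT(\chi(x),y')\le D\cdot d_G(x,y)$ for all $x,y$ (see Definition~\ref{def:clan}).

For non-spanning trees, Filtser and Le obtained distortion $O(\frac{\log n}{\eps})$ with $1+\eps$ expected copies per vertex, and distortion $O(k)$ with $O(n^{1/k})$ expected copies \cite[Theorem~1]{FL21}. Their spanning embeddings have distortion $O(\frac{\log n\log\log n}{\eps})$ and $O(k\log\log n)$, respectively \cite[Theorem~3]{FL21}. Our main result shows that the spanning requirement costs only a constant factor.

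\begin{theorem}[Spanning clan embedding]\label{thm:clan}
For every connected weighted $n$-vertex graph $G$ and every real $k\ge1$, there is a distribution over spanning clan embeddings $(f,\chi)$ of $G$ into trees, each with distortion $O(k)$, such that $\E[|f(x)|]\le n^{1/k}$ for every vertex $x$.

In particular, for every $\eps\in(0,1]$ one can achieve distortion $O(\frac{\log n}{\eps})$ with $\E[|f(x)|]\le1+\eps$.
\end{theorem}

Both statements are tight, even for non-spanning trees. By \cite[Theorem~2]{FL21}, for a small absolute constant $c>0$ there are metrics on which distortion $ck$ forces $\Omega(n^{1+1/k})$ copies in total. For fixed $\eps$ and large $n$, there are also metrics on which distortion $c\frac{\log n}{\eps}$ forces $(1+\eps)n$ copies.

\paragraph{Ramsey spanning trees.}
Abraham, Chechik, Elkin, Filtser and Neiman \cite{ACEFN20} found in every graph a spanning tree in which $n^{1-1/k}$ vertices have stretch $O(k\log\log n)$ to all other vertices. This stretch is never constant. We match the non-spanning bound of Mendel and Naor \cite{MN07} for all $k$.

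\begin{theorem}[Ramsey spanning tree]\label{thm:ramsey}
For every connected weighted $n$-vertex graph $G=(V,E,w)$ and every real $k\ge1$, there is a distribution over pairs $(T,M)$, where $T$ is a spanning tree of $G$ and $M\subseteq V$, such that:
\begin{enumerate}
\item $\Pr[x\in M]\ge n^{-1/k}$ for every $x\in V$.
\item $d_T(x,y)\le O(k)\cdot d_G(x,y)$ for every $x\in M$ and $y\in V$.
\end{enumerate}
In particular, for every $\eps\in(0,1)$ one can achieve stretch $O(\frac{\log n}{\eps})$ with $\Pr[x\in M]\ge1-\eps$.
\end{theorem}

This is again asymptotically tight for arbitrary host trees; see \cite{BLMN05} and, for the second statement, \cite[Theorem~4]{FZ26}. Both of our distributions can be sampled in expected polynomial time, with unit-cost real arithmetic and logarithms. The hidden constants are absolute but very large, and we do not optimize them. Table~\ref{tab} summarizes the results.

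\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Guarantee} & \textbf{Arbitrary tree} & \textbf{Spanning, previous} & \textbf{Spanning, new}\\\hline
$1+\eps$ copies & $O(\frac{\log n}{\eps})$ \cite{FL21} & $O(\frac{\log n\log\log n}{\eps})$ \cite{FL21} & $O(\frac{\log n}{\eps})$\\\hline
$O(n^{1/k})$ copies & $O(k)$ \cite{FL21} & $O(k\log\log n)$ \cite{FL21} & $O(k)$\\\hline
$|M|\ge n^{1-1/k}$ & $O(k)$ \cite{MN07} & $O(k\log\log n)$ \cite{ACEFN20} & $O(k)$\\\hline
\end{tabular}
\caption{Distortion of clan embeddings (first two rows) and Ramsey-type embeddings (last row).}\label{tab}
\end{table}

\subsection{Applications}
Repeated use of the Ramsey construction gives each vertex one tree that serves all of its distances.

\begin{corollary}[Ramsey spanning tree cover]\label{cor:cover}
For every $k\ge1$, every connected weighted $n$-vertex graph has a collection of at most $2kn^{1/k}$ spanning trees in which each vertex $x$ has a home tree $T_x$ satisfying $d_{T_x}(x,y)\le O(k)\cdot d_G(x,y)$ for all $y$.
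\end{corollary}

The routing schemes of \cite{ACEFN20,FL21} improve by the same factor of $\log\log n$. Sizes are in words of $\Theta(\log n)$ bits.

\begin{theorem}[Compact routing]\label{thm:route}
For every $k\ge1$, every connected weighted $n$-vertex graph has a routing scheme with stretch $O(k)$, labels and headers of size $O(\log n)$, and tables of size $O(kn^{1/k})$. If the weights lie in $[1,\mathrm{poly}(n)]$, the tables can instead have expected size $O(n^{1/k})$.
\end{theorem}

For $k=\log n$, the second scheme has stretch $O(\log n)$ and tables of constant expected size.

\subsection{Paper Overview}
\paragraph{Choosing the petal.}
Optimal non-spanning embeddings carve balls around well-chosen centers. They charge each vertex for the growth of the balls around it, and these charges telescope to $O(\log n)$. A petal decomposition must take its targets far from the root of the cluster. A petal may then cut a vertex that was not allowed to be a target, and that vertex may have too little growth to pay for the cut. This is the source of the $\log\log n$ factor.

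We allow every non-root vertex to be a target. Each vertex $x$ has a height $h(x)$, which is its distance from the root up to a factor of two. The final tree connects $x$ to the root by a path of length at most $4h(x)$. Hence $x$ only needs its ball of radius $\Theta(h(x)/k)$ to stay intact.

\paragraph{The potential.}
The potential $\psi(x)\le\ln n$ is a smoothed logarithm of the volume around $x$ at scale $h(x)$. Its derivative with respect to $\ln h(x)$ is the growth $g(x)$. The target $t$ essentially minimizes $(1+g)/h^4$, and the size of its petal is random.

To see the reason for the exponent, consider a vertex $x$ that is $u$ times higher than $t$. The ball that $x$ needs is $u$ times wider. The part of the size distribution that matters to $x$ has a hazard rate that is $u^2$ times larger. Joining the petal lowers $\psi(x)$ by only about $g(x)/u$. The choice of $t$ makes $g(x)$ about $u^4$ times larger, which pays for all three losses. Section~\ref{sec:cut} proves this as a one-step inequality for each vertex, and Section~\ref{sec:petal} constructs the petals.

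\paragraph{The two embeddings.}
For the clan embedding (Section~\ref{sec:clan}), we cover the boundary of each petal by small patches. We embed the patches recursively and hang them from the tree. For the Ramsey tree (Section~\ref{sec:ramsey}), we give up on boundary vertices. For small $k$ this can fail, because a very low petal may put all high vertices on its boundary. When that threatens, the high vertices have growth $\Omega(k)$, so they can afford to lose a factor of two in survival probability. A coin toss then decides which of them to protect.

\subsection{Related Work}
\textbf{Low-stretch spanning trees.}
Highways come from \cite{ABN08}, and petals with halved highway lengths come from \cite{AN19}. Our Lemma~\ref{lem:petal} is a variant of their construction. The closest recent work is \cite{Haj26}. It keeps a protected shortest path in each cluster, proves constant distortion from that path, lets every vertex off the path compete to be a target, and charges separated edges at their local scale. Our construction shares these geometric principles. The analysis in \cite{Haj26} bounds a weighted sum of edge stretches, which does not control all distances from a vertex at once. Our target rule and potential are different, as are the patches and the coin tosses. Telescoping local growth goes back to \cite{FRT04,MN07}, exponential radii are used as in \cite{Bar96}, and carving overlapping balls follows \cite{AP90,FL21}.

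\textbf{Tree covers.}
Elkin and Shabat \cite{ES26} recently constructed spanning tree covers with stretch $(2+\eps)k$ and $O(n^{1/k}\log^2n/\eps)$ trees. They also constructed \emph{almost-Ramsey} covers, in which the home tree depends on the distance scale, with stretch $(4+\eps)k$ and $O(kn^{1/k}\log n/\eps)$ trees. Their constants are far better than ours. Corollary~\ref{cor:cover} gives a single home tree per vertex and uses fewer trees.

\textbf{Other clan embeddings.}
Hop-constrained clan embeddings appear in \cite{Fil21}. The embeddings of minor-free graphs into low-treewidth graphs from \cite{FL21} were improved in \cite{FL22}; we do not address them.

\section{Preliminaries}\label{sec:prelim}
Throughout, $G=(V,E,w)$ is connected, has $n\ge2$ vertices, and has positive edge weights. We identify an induced subgraph $H$ with its vertex set. Its shortest path distance is $d_H$, which may be infinite, and $B_H(x,\rho)=\{y\in H: d_H(x,y)\le\rho\}$. For a path $P$, we write $P[x,y]$ for its subpath from $x$ to $y$.

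\begin{definition}[Spanning clan embedding \cite{FL21}]\label{def:clan}
A spanning clan embedding of $G$ into a weighted tree $\cT$ consists of a partition of $V(\cT)$ into nonempty sets $f(x)$, $x\in V$, and chiefs $\chi(x)\in f(x)$. Whenever an edge of $\cT$ joins a vertex of $f(x)$ to a vertex of $f(y)$, the pair $\{x,y\}$ must be an edge of $G$ with the same weight. The embedding has distortion $D$ if $\min_{y'\in f(y)}d_\cT(\chi(x),y')\le D\cdot d_G(x,y)$ for all $x,y\in V$.
\end{definition}

Paths in $\cT$ project to walks in $G$, so such an embedding never shrinks distances. We fix a real $k\ge1$, a measure $\mu:V\to\R_{>0}$, and the constants
\[
\sigma=10^{-5},\qquad A=10^{20},\qquad \kappa=\frac1{Ak}.
\]

\subsection{The Potential}
A \emph{scaled graph} $(H,\eta)$ is an induced subgraph $H$ of $G$ with a function $\eta:H\to\R_{\ge0}$ satisfying $|\eta(x)-\eta(y)|\le d_H(x,y)$. For $x\in H$ let
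\[
L_x(\rho)=\ln\frac{\mu(B_H(x,\rho))}{\mu(x)}.
\]
This is a nondecreasing step function with $L_x(0)=0$. Let $j_i$ be its jumps and $\rho_i>0$ the radii at which they occur. Define
\begin{equation}\label{eq:Psi}
\Psi_x(s)=\int_0^\infty\frac{L_x(sz)}{(1+z)^2}\,dz=\sum_i j_i\,\frac{s}{s+\rho_i}.
\end{equation}
The \emph{potential} of $x$ is $\psi(x)=\Psi_x(\eta(x))$. Thus $0\le\psi(x)\le\ln\frac{\mu(V)}{\mu(x)}$, and $\psi(x)=0$ when $\eta(x)=0$. Put $\phi(z)=z+2+1/z$. When $\eta(x)>0$, the \emph{growth} and \emph{rank} of $x$ are
\[
g(x)=\eta(x)\,\Psi_x'(\eta(x))=\sum_i\frac{j_i}{\phi(\rho_i/\eta(x))},
\qquad
\rk(x)=\frac{\sigma+g(x)}{\eta(x)^4}.
\]

\begin{lemma}\label{lem:pot}
Let $(H,\eta)$ and $(\hat H,\hat\eta)$ be scaled graphs with $x\in\hat H\subseteq H$, $\eta(x)>0$ and $\hat\eta(x)\le\eta(x)$. Let $\psi$ and $\hat\psi$ be their potentials.
\begin{enumerate}
\item[(P1)] $\psi(x)-\hat\psi(x)\ge\big(1-\frac{\hat\eta(x)}{\eta(x)}\big)g(x)\ge0$. Also $g(x)\le\psi(x)$.
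\item[(P2)] For $0<\rho<\rho'$, we have $L_x(\rho')-L_x(\rho)\le g(x)\cdot\max\{\phi(\rho/\eta(x)),\phi(\rho'/\eta(x))\}$.
\item[(P3)] If $Z\subseteq B_H(x,9\eta(x))$ is disjoint from $\hat H$ and $\mu(Z)\ge\theta\cdot\mu(B_H(x,18\eta(x)))$, then $\psi(x)-\hat\psi(x)\ge\theta/22$.
\end{enumerate}
\end{lemma}
\begin{proof}
Balls in $\hat H$ are contained in the corresponding balls in $H$, so $\hat\psi(x)\le\Psi_x(\hat\eta(x))$. By (\ref{eq:Psi}), $\Psi_x$ is concave and $\Psi_x(0)=0$, which gives (P1). Property (P2) follows from the convexity of $\phi$.

For (P3), let $z\in[9,18]$. The ball $B_H(x,z\eta(x))$ loses at least a $\theta$ fraction of its measure in $\hat H$. Hence the numerator in (\ref{eq:Psi}) decreases by at least $\theta$ on this interval, and it increases nowhere. Finally, $\int_9^{18}(1+z)^{-2}dz=9/190>1/22$.
\end{proof}

\section{A Random Cut}\label{sec:cut}
All our cuts are level sets of the following kind of function.

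\begin{definition}[Sweep]
Let $(H,\eta)$ be a scaled graph and let $t\in H$ have $\tau=\eta(t)>0$. A \emph{sweep} at $t$ is a function $\beta:H\to\R\cup\{-\infty\}$ such that:
\begin{enumerate}
\item[(S1)] $\beta(t)=\tau$, $\beta\le\eta$, and $\beta(y)\ge\beta(x)-4d_H(x,y)$ for all $x,y$.
\item[(S2)] If $\beta(x)+4\kappa\eta(x)\ge\tau/2$, then $d_H(t,x)\le8\eta(x)$.
\end{enumerate}
\end{definition}

Given a sweep, put $\gamma=1+g(t)$. Draw an exponential random variable $\xi$ of mean $1$, and define the \emph{threshold}
\begin{equation}\label{eq:b}
b=\frac\tau2+\frac\tau4\cdot\frac{\gamma}{\gamma+\xi}\ \in\Big(\frac\tau2,\frac{3\tau}4\Big].
\end{equation}
A vertex $x$ is \emph{inner} if $\beta(x)-4\kappa\eta(x)\ge b$, \emph{outer} if $\beta(x)+4\kappa\eta(x)<b$, and a \emph{boundary} vertex otherwise. For a fixed $x$, we denote the probabilities of these events by $\pin$, $\pout$ and $\pbd$.

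If $d_H(t,x)\le\tau/32$, then $\beta(x)\ge7\tau/8$ and $4\kappa\eta(x)\le\tau/8$, so $x$ is always inner. In particular, the \emph{core} $Z=B_H(t,\tau/64)$ consists of inner vertices. If $\eta(x)\le\tau/3$, then $x$ is always outer, because $\beta\le\eta$.

\begin{lemma}[Cut lemma]\label{lem:cut}
Let $x$ satisfy $\pbd>0$ and $\rk(x)\ge\rk(t)$. Put
\[
u=\frac{\eta(x)}{\tau},\qquad \delta_1=\frac{g(x)}{6u},\qquad \delta_0=\frac{e^{-200u\gamma}}{22}.
\]
Then $u>1/3$ and $\delta_0\le\delta_1\le g(x)/2$. Moreover:
\begin{enumerate}
\item[(a)] If $(\hat H,\hat\eta)$ is as in Lemma~\ref{lem:pot} and $\hat H\cap Z=\emptyset$, then $\hat\psi(x)\le\psi(x)-\delta_0$.
\item[(b)] If $\kappa u^2\le\sigma$, then $\pin e^{\delta_1/k}+\pout e^{\delta_0/k}\ge1$.
\item[(c)] For every value of $u$, $\ \pin e^{-\delta_1/k}+(1-\pin)e^{-\delta_0/k}+\pbd e^{-g(x)/(2k)}\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
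Write $\eta=\eta(x)=u\tau$. Since $\pbd>0$, the preceding observations and (S2) give $u>1/3$ and $\tau/32<d_H(t,x)\le8\eta$. Hence $Z\subseteq B_H(x,9\eta)$ and $B_H(x,18\eta)\subseteq B_H(t,26\eta)$. Both $\phi(1/64)$ and $\phi(26u)$ are at most $200u$, so (P2) applied at $t$ gives
\begin{equation}\label{eq:core}
\mu(Z)\ge e^{-200u\,g(t)}\,\mu(B_H(x,18\eta)).
\end{equation}
Part (a) now follows from (P3).

\medskip\noindent\emph{The growth of $x$ is large.}
The rank assumption says that $\sigma+g(x)\ge u^4(\sigma+g(t))$. Suppose that $g(x)\le\sigma$. Then $u<1.2$ and $u\,g(t)\le2\sigma/u^3\le54\sigma$, so the factor in (\ref{eq:core}) is at least $1/2$. The sets $Z$ and $B_H(x,\tau/64)$ are disjoint subsets of $B_H(x,9\eta)$. Therefore $L_x(9\eta)-L_x(\tau/64)\ge\ln\frac32$. Both $\phi(\frac1{64u})$ and $\phi(9)$ are at most $80$, so (P2) gives $g(x)\ge\frac1{80}\ln\frac32>\sigma$, a contradiction.

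Thus $g(x)>\sigma$, and $2g(x)\ge u^4(\sigma+g(t))\ge\sigma u^4\gamma$. That is,
\begin{equation}\label{eq:growth}
g(x)\ge\frac{\sigma u^4\gamma}{2},\qquad \delta_1\ge\frac{\sigma u^3\gamma}{12}.
\end{equation}
In particular $\delta_1\ge\sigma/324>e^{-66}>\delta_0$. Also $\delta_1\le g(x)/2$, since $u>1/3$.

\medskip\noindent\emph{Proof of (b).}
Let $z(\xi)=\gamma/(\gamma+\xi)$, with $z(\infty)=0$. There are $0\le\xi_1<\xi_2\le\infty$ such that $x$ is outer exactly when $\xi<\xi_1$, and inner exactly when $\xi\ge\xi_2$. The thresholds that make $x$ a boundary vertex lie in an interval of length $8\kappa\eta$. Hence
\[
z(\xi_1)-z(\xi_2)\le32\kappa u .
\]
Put $\Lambda=203u\gamma$, so that $\Lambda>67$ and $\gamma+\Lambda\le206u\gamma$. It suffices to prove
\begin{equation}\label{eq:pbd}
\pbd\le\pin(e^{\delta_1/k}-1)+\pout(e^{\delta_0/k}-1).
\end{equation}

\textbf{Case 1: $\xi_1\ge\Lambda$.} The density of the random variable $z(\xi)$ is $e^{-\xi}(\gamma+\xi)^2/\gamma$, which decreases in $\xi$ for $\xi\ge1$. Using $u^3\gamma\le(u\gamma)^3\le e^{3u\gamma}$, we get
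\[
\pbd\le32\kappa u\cdot206^2u^2\gamma\, e^{-203u\gamma}\le3\cdot10^7\kappa\,\delta_0\le\frac{\delta_0}{2k}.
\]
As $\pout=1-e^{-\xi_1}\ge1/2$, inequality (\ref{eq:pbd}) follows.

\textbf{Case 2: $\xi_1<\Lambda$.} Now $z(\xi_1)\ge\frac1{206u}$. The assumption $\kappa u^2\le\sigma$ gives $32\kappa u\le\frac1{412u}$, so $z(\xi_2)\ge\frac1{412u}$. By (\ref{eq:growth}),
\[
\xi_2-\xi_1=\gamma\,\frac{z(\xi_1)-z(\xi_2)}{z(\xi_1)z(\xi_2)}\le3\cdot10^6\kappa u^3\gamma\le\frac{\delta_1}{k}.
\]
As $\pbd=\pin(e^{\xi_2-\xi_1}-1)$, inequality (\ref{eq:pbd}) follows again.

\medskip\noindent\emph{Proof of (c).}
If $\kappa u^2\le\sigma$, multiply (\ref{eq:pbd}) by $e^{-g(x)/(2k)}$. Since $\delta_0\le\delta_1\le g(x)/2$, this gives
\[
\pbd e^{-g(x)/(2k)}\le\pin(1-e^{-\delta_1/k})+\pout(1-e^{-\delta_0/k}),
\]
which implies (c). Otherwise $1/k=A\kappa>10^{15}/u^2$. Using $\delta_0/u^2\le1$ and $44u^2\le e^{14u}$, we obtain
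\[
1-e^{-\delta_0/k}\ge\frac{\delta_0}{2u^2}\ge e^{-214u\gamma}.
\]
On the other hand, (\ref{eq:growth}) gives $g(x)/(2k)\ge10^9u^2\gamma\ge214u\gamma$. So the left side of (c) is at most $e^{-\delta_0/k}+e^{-g(x)/(2k)}\le1$.
\end{proof}

\section{Petals}\label{sec:petal}
A \emph{cluster} $(X,r,P)$ consists of a connected induced subgraph $X$, a \emph{root} $r\in X$, and a \emph{highway} $P$. The highway is a shortest path of $X$ that starts at $r$; it may be the single vertex $r$. Define lengths $\ell=w/2$ on the edges of $P$ and $\ell=w$ on the other edges of $X$. The resulting distance satisfies $d_X/2\le d_\ell\le d_X$.

The \emph{height} of $v$ is $h(v)=d_\ell(r,v)$. The path $P$ is also $\ell$-shortest, and $h(v)=d_X(r,v)/2$ for $v\in P$. Potentials, growths and ranks in a cluster always refer to the scaled graph $(X,h)$. A spanning tree $T$ of $X$ is \emph{good} if it contains $P$ and $d_T(r,v)\le4h(v)$ for all $v\in X$.

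Fix a \emph{target} $t\ne r$ and let $\tau=h(t)$. Choose an $\ell$-shortest path $Q$ from $r$ to $t$ that follows $P$ up to a vertex $q$ and never meets $P$ afterwards. Such a path exists, since any $\ell$-shortest path can be rerouted along $P$ up to its last vertex on $P$. Define
\begin{equation}\label{eq:beta}
\beta(v)=\max_{p\in Q}\{2h(v)-h(p)-2d_\ell(p,v)\}.
\end{equation}
This is a sweep at $t$. Indeed, $h(v)\le h(p)+d_\ell(p,v)$ implies $\beta\le h$, with equality on $Q$, and each term in (\ref{eq:beta}) is $4$-Lipschitz in $v$. For (S2), its hypothesis gives $h(x)\ge\tau/3$, whence $d_X(t,x)\le2(\tau+h(x))\le8h(x)$.

For $b\in[\tau/2,3\tau/4]$, the \emph{petal} is $W=\{v:\beta(v)\ge b\}$ and the \emph{remainder} is $Y=X\setminus W$. Let $r_W$ be the first vertex of $Q$ with height at least $b$, and let $y$ be its predecessor on $Q$. Then $r,y\in Y$ and $r_W,t\in W$.

\begin{lemma}[Splitting a cluster]\label{lem:petal}
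There are highways for which $(Y,r,P_Y)$ and $(W,r_W,P_W)$ are clusters, with heights $h_Y$ and $h_W$, such that:
\begin{enumerate}
\item $h_Y=h$ on $Y$, and $h_W\le h-\tau/4$ on $W$.
\item Let $T$ be obtained by joining good trees of these two clusters with the edge $\{y,r_W\}$. Then $T$ is good for $(X,r,P)$, and
\begin{equation}\label{eq:credit}
d_T(r,r_W)\le4\,(h(v)-h_W(v))\qquad\text{for all }v\in W.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
A vertex $v$ lies in $W$ exactly when it has a \emph{witness}, that is, a vertex $p\in Q$ with
\begin{equation}\label{eq:witness}
d_\ell(p,v)\le h(v)-\frac{h(p)+b}{2}.
\end{equation}
Since $h(v)\le h(p)+d_\ell(p,v)$, every witness has $h(p)\ge b$. So witnesses lie on $Q[r_W,t]$, and this path is contained in $W$.

A witness $p$ for $v$ is also a witness for every vertex on an $\ell$-shortest path from $p$ to $v$. Hence these paths lie in $W$, and $W$ is connected. Moreover, $p$ is a witness for every vertex that has an $\ell$-shortest path from $r$ through $v$. Hence $\ell$-shortest paths from $r$ to vertices of $Y$ stay in $Y$. In both cases below, $Y$ keeps its lengths $\ell$, and so $h_Y=h$. Fix $v\in W$ and a witness $p$ for it.

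\textbf{Case 1: $r_W\in P$.} The vertices of $P$ before $r_W$ have height less than $b$, so they lie in $Y$. The vertex $r_W$ is a witness for itself and for all later vertices of $P$. Let $P_Y$ and $P_W$ be these two parts of $P$. Both new clusters keep the lengths $\ell$. By (\ref{eq:witness}) and $h(p)-b\le\tau/2\le h(r_W)$,
\[
h_W(v)\le h(p)-h(r_W)+d_\ell(p,v)\le h(v)-h(r_W)+\frac{h(p)-b}{2}\le h(v)-\frac{h(r_W)}2 .
\]
This proves the first assertion. The tree $T$ contains $P$, so $d_T(r,r_W)=2h(r_W)$, and (\ref{eq:credit}) follows.

\textbf{Case 2: $r_W\notin P$.} Here $h(q)<b$. We first show that $P\subseteq Y$. Take $v'\in P$ and $p'\in Q[r_W,t]$. Walk from $r$ to $p'$ along $Q$, and then to $v'$ along a shortest path. Comparing its $w$-length with $d_X(r,v')$ gives
\[
2h(v')=d_X(r,v')\le2h(q)+(h(p')-h(q))+2d_\ell(p',v').
\]
Thus $2h(v')-h(p')-2d_\ell(p',v')\le h(q)<b$, and $v'$ has no witness.

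Set $P_Y=P$ and $P_W=Q[r_W,t]$. Since $W$ avoids $P$, we have $\ell=w$ on $W$. The $w$-length of $P_W$ is therefore $d_\ell(r_W,t)\le d_W(r_W,t)$, so $P_W$ is a shortest path of $W$. In the new cluster its edges are halved, and hence
\[
h_W(v)\le\frac{h(p)-h(r_W)}2+d_\ell(p,v)\le h(v)-\frac{h(r_W)+b}{2}.
\]
This proves the first assertion. The edge $\{y,r_W\}$ has weight $h(r_W)-h(y)$, and $h(y)<b\le h(r_W)$. Therefore
\[
d_T(r,r_W)\le4h(y)+h(r_W)-h(y)\le2\,(h(r_W)+b),
\]
which gives (\ref{eq:credit}).

In both cases $T$ contains $P$. For $v\in W$, inequality (\ref{eq:credit}) gives $d_T(r,v)\le d_T(r,r_W)+4h_W(v)\le4h(v)$. For $v\in Y$, the same bound holds because $h_Y=h$.
\end{proof}

To \emph{split a cluster at $t$} means to apply Lemma~\ref{lem:petal} with the random threshold (\ref{eq:b}). By (P1), a split never increases a potential. For a vertex $x$ to which Lemma~\ref{lem:cut} applies, we can say more:
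\begin{equation}\label{eq:drop}
\text{$\psi(x)$ drops by at least $\delta_1$ if $x$ is inner, and by at least $\delta_0$ in every outcome.}
\end{equation}
Indeed, inner vertices lie in $W$. If $x\in W$, then by (P1) the drop is at least $g(x)/(4u)\ge\delta_1\ge\delta_0$. If $x\in Y$, then Lemma~\ref{lem:cut}(a) applies, since the core lies in $W$.

\section{Spanning Clan Embedding}\label{sec:clan}
We prove Theorem~\ref{thm:clan} in the following weighted form.

\begin{lemma}\label{lem:clan}
There is a random spanning clan embedding of $G$ into a tree, always with distortion at most $48/\kappa+4$, such that $\E[|f(x)|]\le(\mu(V)/\mu(x))^{1/k}$ for every $x\in V$.
\end{lemma}

The counting measure gives the first statement of Theorem~\ref{thm:clan}. The choice $k=\ln n/\ln(1+\eps)$ gives the second.

\subsection{Covering by Patches}
\begin{lemma}\label{lem:patch}
Let $(H,\eta)$ be a scaled graph with $\eta>0$. There is a random family $\cC$ of at most $|H|$ connected induced subgraphs $C\subseteq H$, called patches, with centers $t_C\in C$, such that:
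\begin{enumerate}
\item $d_C(t_C,x)\le\eta(x)/2$ for every $C\in\cC$ and $x\in C$.
\item For every $x\in H$, some patch contains $B_H(x,\kappa\eta(x)/2)$.
\item For every $x\in H$, we have $\E\big[\sum_{C\ni x}e^{\psi_C(x)/k}\big]\le e^{\psi(x)/k}$. Here $\psi_C$ is the potential in the cluster $C$ with root $t_C$ and a one-vertex highway.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $|H|$; the empty graph needs no patches. Let $t$ have minimum rank, put $\tau=\eta(t)$, and let $\beta(x)=\tau-4d_H(t,x)$. Property (S1) holds because $\eta$ is $1$-Lipschitz. If $\beta(x)+4\kappa\eta(x)\ge\tau/2$, then
\[
d_H(t,x)\le\frac\tau8+\kappa\eta(x)\le\frac{\eta(x)+d_H(t,x)}{8}+\kappa\eta(x),
\]
so $d_H(t,x)\le\eta(x)/2$. In particular, $\beta$ is a sweep.

Draw the threshold $b$. Let $C$ consist of the vertices that are not outer, and let $\hat H$ consist of those that are not inner. Output $C$ with center $t$, and recurse on $(\hat H,\eta)$. This graph is smaller, since it misses the core.

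The quantity $\beta+4\kappa\eta$ does not decrease along a shortest path towards $t$. Hence $C$ is connected, and $d_C(t,x)=d_H(t,x)\le\eta(x)/2$ on $C$. This proves the first assertion.

Every $v\in B_H(x,\kappa\eta(x)/2)$ has $\beta(v)$ within $2\kappa\eta(x)\le4\kappa\eta(v)$ of $\beta(x)$. If $\beta(x)\ge b$, the ball therefore lies in $C$. Otherwise it lies in $\hat H$, where it is a ball of the same radius. The second assertion follows by induction.

For the third assertion, suppose first that $\pbd=0$. Then $x$ lies in exactly one of $C$ and $\hat H$, where its potential is at most $\psi(x)$, and induction applies. Otherwise we use Lemma~\ref{lem:cut}. In $C$ the potential of $x$ is at most $\psi(x)-g(x)/2\le\psi(x)-\delta_1$, by (P1). In $\hat H$ it is at most $\psi(x)-\delta_0$, by part (a). By induction, the expectation is at most
\[
e^{\psi(x)/k}\Big(\pin e^{-\delta_1/k}+\pbd e^{-g(x)/(2k)}+(1-\pin)e^{-\delta_0/k}\Big),
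\]
and part (c) completes the proof.
\end{proof}

\subsection{The Construction}
For a cluster $(X,r,P)$ we construct a spanning clan embedding of $X$ into a tree $\cT$. The tree $\cT$ contains a distinguished copy $T$ of a good tree of the cluster, called its \emph{skeleton}. We denote the skeleton copy of a vertex by the vertex itself. If $|X|=1$, then $\cT$ is a single vertex. Otherwise we proceed as follows.
\begin{enumerate}
\item Split the cluster at a vertex $t\ne r$ of minimum rank, obtaining $W$ and $Y$. Let $S$ be the subgraph induced by the boundary vertices. The root is outer, so $r\notin S$.
\item Apply Lemma~\ref{lem:patch} to $(S,h/2)$. The \emph{children} of $X$ are $Y$, $W$, and the patches. Each patch is a cluster rooted at its center, with a one-vertex highway.
\item Embed every child recursively. Join the skeletons of $Y$ and $W$ with the edge $\{y,r_W\}$. The joined skeleton $T$ is good by Lemma~\ref{lem:petal}. For each patch $C$, identify the root of its skeleton with the vertex $t_C$ of $T$. The resulting tree is $\cT$.
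\item For each $x\in X$, choose a child containing $B_x=B_X(x,\kappa h(x)/4)$. Let $\chi(x)$ be the chief of $x$ in that child.
\end{enumerate}
Every child has fewer vertices than $X$, so the recursion terminates.

To see that Step 4 is possible, suppose that $B_x$ meets both $W$ and $Y$. The values of $\beta$ on $B_x$ differ by at most $2\kappa h(x)$, which is at most $4\kappa h(v)$ for every $v\in B_x$. Some of these values are at least $b$, and some are less than $b$. Hence every $v\in B_x$ is a boundary vertex. Thus $B_x=B_S(x,\kappa h(x)/4)$, and Lemma~\ref{lem:patch} provides a patch containing it.

\subsection{Proof of Lemma~\ref{lem:clan}}
We prove three claims about the embedding of a cluster, each by induction on $|X|$. All three are trivial when $|X|=1$.

\begin{claim}\label{clm:chief}
$d_\cT(r,\chi(x))\le8h(x)$ for every $x\in X$.
\end{claim}
\begin{proof}
If the chief comes from $Y$, this is the induction hypothesis. If it comes from $W$, then by (\ref{eq:credit}) the distance is at most $4(h(x)-h_W(x))+8h_W(x)\le8h(x)$. If it comes from a patch $C$, then $d_C(t_C,x)\le h(x)/4$, and so $h(t_C)\le5h(x)/4$. The distance is then at most $4h(t_C)+8d_C(t_C,x)\le7h(x)$.
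\end{proof}

\begin{claim}
For all $x,v\in X$, some $v'\in f(v)$ satisfies $d_\cT(\chi(x),v')\le(48/\kappa+4)\,d_X(x,v)$.
\end{claim}
\begin{proof}
If $v\in B_x$, the child chosen in Step 4 contains a shortest path of $X$ from $x$ to $v$, and induction applies. Otherwise $h(x)<4d_X(x,v)/\kappa$, and we use the skeleton copy of $v$. By Claim~\ref{clm:chief},
\[
d_\cT(\chi(x),v)\le8h(x)+4h(v)\le12h(x)+4d_X(x,v)\le(48/\kappa+4)\,d_X(x,v).\qedhere
\]
\end{proof}

\begin{claim}
$\E[|f(x)|]\le e^{\psi(x)/k}$ for every $x\in X$.
\end{claim}
\begin{proof}
If $\pbd=0$, then $x$ lies in a single child, where its potential is no larger, and induction applies. Otherwise $x\ne r$, and Lemma~\ref{lem:cut} applies by the choice of $t$.

Condition on the threshold. By induction and (\ref{eq:drop}), the child $W$ or $Y$ containing $x$ contributes at most $e^{(\psi(x)-\delta_1)/k}$ copies in expectation if $x$ is inner. It contributes at most $e^{(\psi(x)-\delta_0)/k}$ otherwise.

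The patches contribute only if $x$ is a boundary vertex. By (P1), the potential of $x$ in $(S,h/2)$ is at most $\psi(x)-g(x)/2$. By induction and Lemma~\ref{lem:patch}, the patches then contribute at most $e^{(\psi(x)-g(x)/2)/k}$ copies in expectation. Averaging over the threshold and applying Lemma~\ref{lem:cut}(c) proves the claim.
\end{proof}

Run the construction on $G$ with an arbitrary root and a one-vertex highway. Since $\psi(x)\le\ln\frac{\mu(V)}{\mu(x)}$, the last two claims prove Lemma~\ref{lem:clan}. \qed

\medskip
Each call does polynomial work outside its recursive calls and has at most $n+2$ children. Each call with $|X|\ge2$ adds its own edge to the output. For the counting measure, the output has at most $n^2$ vertices in expectation, so the expected running time is polynomial.

\section{Ramsey Spanning Trees}\label{sec:ramsey}
Theorem~\ref{thm:ramsey} follows from the next lemma, applied to the counting measure with $2k$ in place of $k$. For the last statement of the theorem, take $k=\max\{1,\ln n/\eps\}$.

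\begin{lemma}\label{lem:ramsey}
There is a random spanning tree $T$ of $G$ and a random set $M\subseteq V$ such that $d_T(x,v)\le(8/\kappa+4)\,d_G(x,v)$ for all $x\in M$ and $v\in V$, and $\Pr[x\in M]\ge(\mu(x)/\mu(V))^{2/k}$ for all $x\in V$.
\end{lemma}

\subsection{The Construction}
We maintain a partition of $V$ into clusters. Initially $G$ is the only cluster, with an arbitrary root and a one-vertex highway, and all vertices are \emph{alive}. Whenever a cluster is split, its boundary vertices die. Dead vertices stay in their clusters and keep their measure. A vertex is \emph{active} if it is alive and is not the root of its cluster.

While some cluster $(X,r,P)$ has at least two vertices, we perform one \emph{round} on it. If it has no active vertex, we split it at an arbitrary $t\ne r$. Otherwise, let $\Delta$ be the largest height of an active vertex in $X$, and let $t$ be an active vertex of minimum rank.
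\begin{itemize}
\item If $\kappa(\Delta/h(t))^2\le\sigma$, split the cluster at $t$.
\item Otherwise, hold a \emph{lottery}. Let $U$ be the set of active vertices of $X$ with height in $(\Delta/2,\Delta]$, and let $U'$ be the set of those with height in $(\Delta/6,\Delta/2]$. These are the \emph{participants}. Toss a fair coin.
\begin{itemize}
\item On heads, kill all of $U$.
\item On tails, kill all of $U'$. Then, as long as the cluster containing $r$ has a living vertex of $U$, split that cluster at such a vertex of minimum current rank.
\end{itemize}
\end{itemize}
Every round kills a vertex or splits a cluster, so there are fewer than $2n$ rounds. At the end, all clusters are single vertices. Let $M$ be the set of living vertices, and let $T$ consist of the edges $\{y,r_W\}$ of all splits. By Lemma~\ref{lem:petal} and induction, $T$ restricts to a good tree on every cluster that ever appeared.

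\subsection{Proof of Lemma~\ref{lem:ramsey}}
\paragraph{Stretch.}
Let $x\in M$ and $v\ne x$, and fix a shortest path from $x$ to $v$ in $G$. Consider the first split that separates two vertices of this path, and let $X$ be the cluster being split. Then $d_X(x,v)=d_G(x,v)$. Since $x$ is inner or outer, (S1) shows that $B_X(x,\kappa h(x))$ lies on one side of the split. Hence $d_G(x,v)>\kappa h(x)$, and
\[
d_T(x,v)\le4h(x)+4h(v)\le8h(x)+4d_G(x,v)\le(8/\kappa+4)\,d_G(x,v).
\]

\paragraph{Survival probability.}
Fix $x\in V$, and let $\psi_0\le\ln\frac{\mu(V)}{\mu(x)}$ be its initial potential.

\begin{claim}\label{clm:valid}
In every split of the cluster of $x$ in which $x$ is alive and $\pbd>0$, we have $\rk(x)\ge\rk(t)$ and $\kappa u^2\le\sigma$, where $t$ is the target and $u=h(x)/h(t)$.
\end{claim}
\begin{proof}
The root is always outer, so $x$ is active. Outside a lottery, the claim follows from the choice of $t$ and the test preceding the split. In a lottery, heights in the cluster containing $r$ do not change, and each target has height greater than $\Delta/2$. So $\pbd>0$ implies $h(x)>h(t)/3>\Delta/6$. As $U'$ is dead, $x\in U$. Thus $x$ was a candidate for the target, and $u<2$.
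\end{proof}

\begin{claim}\label{clm:lottery}
In every execution, $x$ participates in at most $40\kappa\psi_0$ lotteries.
\end{claim}
\begin{proof}
Suppose that $x$ participates in $N\ge1$ lotteries. Let $\Delta_j$ be the value of $\Delta$ in the $j$-th of them. Let $h_j$, $g_j$ and $\psi_j$ be the height, growth and potential of $x$ when it begins. Then $\Delta_j/6<h_j\le\Delta_j$. The vertex $t$ whose test triggered this lottery satisfies $\rk(t)\le\rk(x)$ and $(\Delta_j/h(t))^2>\sigma/\kappa$. Therefore
\[
\sigma+g_j\ge\sigma\Big(\frac{\Delta_j}{6h(t)}\Big)^4>\frac{\sigma^3}{6^4\kappa^2}\ge\frac2\kappa,
\]
using $\kappa\le10^{-20}$. So $g_j\ge1/\kappa$.

Suppose that $x$ is still active at the end of this round. After heads, all active vertices in its cluster have height at most $\Delta_j/2$. After tails, $x$ lies in a petal whose target had height greater than $\Delta_j/2$. By Lemma~\ref{lem:petal}, the active vertices of that petal have height at most $7\Delta_j/8$. Heights never increase, so in both cases $\Delta_{j+1}\le7\Delta_j/8$.

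Since $(7/8)^{20}<1/12$, we have $h_{j+20}\le h_j/2$ whenever $j+20\le N$. By (P1), $\psi_j-\psi_{j+20}\ge\frac1{2\kappa}$ for such $j$. Also $\psi_j\ge g_j\ge1/\kappa$ for every $j$. Summing over $j=1,21,41,\dots$ gives $\psi_0\ge\lceil N/20\rceil/(2\kappa)$.
\end{proof}

At any moment, let $N$ count the coin tosses in which $x$ has participated so far, and let $\psi(x)$ be its current potential. Consider
\[
\Phi=\mathbf 1[x\text{ is alive}]\cdot2^{N}\cdot e^{-\psi(x)/k}.
\]
We check that $\Phi$ is a submartingale, with one step for each coin toss and each split.
\begin{itemize}
\item A coin toss in which $x$ participates doubles $\Phi$ or sets it to zero, with equal probability. Other tosses, and splits of other clusters, do not change $\Phi$.
\item A split of the cluster of $x$ with $\pbd=0$ does not decrease $\Phi$.
\item If $x$ is alive and $\pbd>0$, then Claim~\ref{clm:valid} allows us to use (\ref{eq:drop}) and Lemma~\ref{lem:cut}(b). In expectation, $\Phi$ is multiplied by at least $\pin e^{\delta_1/k}+\pout e^{\delta_0/k}\ge1$.
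\end{itemize}
The number of steps is bounded. Initially $\Phi=e^{-\psi_0/k}$, and at the end $\psi(x)=0$. By Claim~\ref{clm:lottery},
\[
\Pr[x\in M]\ge2^{-40\kappa\psi_0}\,e^{-\psi_0/k}\ge e^{-2\psi_0/k}\ge\Big(\frac{\mu(x)}{\mu(V)}\Big)^{2/k}.
\]
This proves Lemma~\ref{lem:ramsey}. \qed

\section{Applications}
\subsection{Ramsey Spanning Tree Covers}
\begin{proof}[Proof of Corollary~\ref{cor:cover}]
We iterate as in \cite{MN07,ACEFN20}. Let $U\ne\emptyset$ be the set of vertices that do not yet have a home tree. Set $\mu=1$ on $U$ and $\mu=1/n$ elsewhere, so that $\mu(V)\le2|U|$. By Lemma~\ref{lem:ramsey} with parameter $2k$, some spanning tree can serve as home to at least $|U|(2|U|)^{-1/k}\ge\frac12|U|^{1-1/k}$ vertices of $U$. By concavity, removing them decreases $|U|^{1/k}$ by at least $\frac1{2k}$. So at most $2kn^{1/k}$ trees are used.
\end{proof}

Gluing these trees at one vertex gives a spanning clan embedding with distortion $O(k)$ and at most $2kn^{1/k}$ copies of each vertex in the worst case.

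\subsection{Compact Routing}
\begin{proof}[Proof of Theorem~\ref{thm:route}]
Thorup and Zwick \cite{TZ01} route in an $n$-vertex tree with stretch $1$, tables of size $O(1)$, and labels and headers of size $O(\log n)$. As in \cite{ACEFN20}, each vertex stores its table for every tree of Corollary~\ref{cor:cover}. Its label names its home tree and contains its label in that tree. Packets travel in the home tree of their destination. This proves the first statement.

For the second, we use the reduction in the proof of \cite[Theorem~6]{FL21}. Its input is a spanning clan embedding with distortion $D$ into a tree of polynomial size and aspect ratio. Its output is a routing scheme with stretch $2D$, labels and headers of size $O(\log n)$, and a table of size $O(|f(x)|)$ at each vertex $x$. The tree of Theorem~\ref{thm:clan} has at most $2n^2$ vertices with probability at least $1/2$. Conditioning on this event at most doubles each $\E[|f(x)|]$, and the reduction then applies.
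\end{proof}

\end{document}
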